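# The minimal size of spherical designs with rational coordinates

Claude

*Autonomous unpublished manuscript*

**Summary.** A spherical $t$-design is a finite subset of the sphere $S^d$ whose unweighted average reproduces the integral of every polynomial of degree at most $t$. With real coordinates, $O(t^d)$ points suffice. It has been asked whether this remains true when all coordinates must be rational. We show that it fails in every dimension, and for $d\ge5$ we find the true size to within a factor of two: for large $t$, the smallest rational $t$-design has between $\frac32\cdot2^t$ and $3\cdot2^t$ points. Moreover, every size from $3\cdot2^t$ upward occurs. The lower bound comes from a 2-adic congruence. For the upper bound, we solve the design equations over the completions of $\mathbb Q$, approximate these solutions by rational points, and remove the remaining imbalance exactly with an absorbing set of subexponential size. We apply the result to Hilbert's identities with equal coefficients.

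## 1 Introduction

Spherical designs were introduced by Delsarte, Goethals and Seidel [1], who showed that a $t$-design on $S^d$ needs at least a constant times $t^d$ points. Seymour and Zaslavsky [2] proved that designs always exist, and Bondarenko, Radchenko and Viazovska [3] proved that the order $t^d$ is attained. These existence proofs move points continuously, so they give no control over the arithmetic of the coordinates. It is natural to ask what it costs to make all coordinates rational. If positive weights are allowed, there is essentially no cost, because Carathéodory's theorem gives a weighted rule on $O(t^d)$ rational points. The difficulty lies in making the weights equal.

Earlier work on this question falls into two lines. The first concerns existence and construction. Cui, Xia and Xiang [4] obtained rational designs on rational polytopes, and spherical designs in which all coordinates but one are rational. Xiang [5] built explicit spherical designs from related ideas. Connections with the Hilbert–Kamke and Prouhet–Tarry–Escott problems were developed in [6, 7].

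The second line concerns size. Cheng, Hu and Yu [8] study the smallest rational designs on the circle and give explicit designs in higher dimensions. Misawa, Sawa and Špiranec [9] prove an exponential lower bound on the circle. Their Problem 5.8 raises the question of the dimensions in which rational designs of size $O(t^d)$ exist, and asks for bounds on the number of points and on the denominators. We know of no dimension $d\ge2$ in which the order of the minimal size has been determined.

In this paper, we determine that order for every $d\ge5$. It is $2^t$, with constants that do not depend on $d$. We also show that no dimension admits a polynomial bound. Our claim concerns size, and we claim no priority for existence alone. Section 2 sets up the moment equations. Section 3 states the bounds and the two results behind the construction. Section 4 gives the application, and Section 5 lists what remains open. The proofs of the four propositions are in Appendices A–D.

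## 2 Rational designs as an exact balancing problem

### 2.1 The Moment Equations

Write $n=d+1$, and let $\sigma$ be the uniform probability measure on $S^d\subset\mathbb R^n$. A nonempty finite set $X\subset S^d$ is a *$t$-design* if
$$\frac1{|X|}\sum_{x\in X}f(x)=\int f\,d\sigma$$
for all polynomials $f$ of degree at most $t$. It is *rational* if $X\subset\mathbb Q^n$. Points are distinct unless we say otherwise. Since powers of linear forms span the polynomials, an equivalent condition is
$$\sum_{x\in X}\langle w,x\rangle^k=|X|\,\gamma_k\langle w,w\rangle^{k/2},\qquad 1\le k\le t,\tag{1}$$
where $\gamma_k=\int x_1^k\,d\sigma$ is rational and vanishes for odd $k$.

Throughout, $d$ is fixed, and $C$ denotes a constant that depends only on $d$ and may change between occurrences. A positive number is *moderate* if it is at most $\exp(t^C)$. A rational object has *moderate height* if its numerators and denominators are moderate. Products of $t^C$ moderate numbers are moderate. Determinants and inverses of matrices of order at most $t^C$ and moderate height again have moderate height.

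Let $H_k$ be the space of real homogeneous harmonic polynomials of degree $k$, and put $D_k=\dim H_k$. By Cramer's rule, $H_k$ has a basis with integer coefficients of moderate height. Evaluation of this basis defines $\Phi_k:\mathbb R^n\to\mathbb R^{D_k}$. Put
$$\Phi=(\Phi_1,\dots,\Phi_t),\qquad D=\sum_{k=1}^tD_k\le t^C,\qquad \Phi(X)=\sum_{x\in X}\Phi(x).$$
We call $\Phi(X)$ the *imbalance* of $X$ and measure it in the maximum norm. The set $X$ is a $t$-design exactly when $\Phi(X)=0$.

### 2.2 The Obstruction at the Prime 2

A one-variable example shows where $2^t$ comes from. Suppose that 2-adic integers $y_1,\dots,y_N$ have vanishing power sums in degrees $1,\dots,t$. Then $\sum_i\binom{y_i}{k}=0$ for $1\le k\le t$. Expanding $(-1)^y=(1-2)^y$ gives
$$\sum_i(-1)^{y_i}\equiv N\pmod{2^{t+1}},$$
so the number of odd $y_i$ is divisible by $2^t$. Obstructions of this kind are classical in the Hilbert–Kamke problem; see Arkhipov [10].

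For a rational design, (1) is a polynomial identity over $\mathbb Q$, so it also holds for $w\in\mathbb Q_2^n$. When $n\ge5$, there is such a $w\ne0$ with $\langle w,w\rangle=0$. After scaling, the numbers $\langle w,x\rangle$ are an instance of the example. Our main task is to show that, up to a constant factor, no further obstruction arises.

## 3 Size Bounds and Exact Correction

### 3.1 Lower Bounds

The argument above works at every prime, and it improves when there are several isotropic directions. The proof is given in Appendix A.

**Proposition 1** (Local lower bounds). *Let $t\ge2$, and let $X$ be a rational $t$-design on $S^d$, with repeated points allowed.*

*(a) If $\langle w,w\rangle$ vanishes on a subspace of $\mathbb Q_p^n$ of dimension $r\ge1$, then*
$$|X|\ge(1+p^{-1}+\dots+p^{1-r})\,p^{\lfloor t/(p-1)\rfloor}.$$

*(b) Consequently, $|X|$ is at least $5^{\lfloor t/4\rfloor}$ for $d\ge1$, at least $3^{\lfloor t/2\rfloor}$ for $d\ge2$, at least $2^t$ for $d\ge4$, and at least $\frac32\cdot2^t$ for $d\ge5$.*

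The bound in (a) can be attained. The 240 roots of $E_8$ form a 7-design on $S^7$. At unit length they can be written with coordinates in $\{0,\pm\frac12,\pm1\}$. The sum of eight squares is hyperbolic over $\mathbb Q_2$, so $r=4$, and the bound equals $\frac{15}8\cdot2^7=240$.

### 3.2 Upper Bounds

The following is our main result. It is proved in Appendix D.

**Proposition 2** (Designs of optimal order). *For every $d\ge5$ there is $t_0(d)$ such that the following hold for $t\ge t_0(d)$.*

*(a) For every integer $N\ge3\cdot2^t$, there is a rational $t$-design on $S^d$ with exactly $N$ distinct points.*

*(b) If also $N<6\cdot2^t$, its coordinates can be given a common denominator of at most $\exp(t^C)$.*

Write $N_{\mathbb Q}(d,t)$ for the minimal size. Propositions 1 and 2 give
$$\tfrac32\cdot2^t\le N_{\mathbb Q}(d,t)\le3\cdot2^t\qquad(d\ge5,\ t\ge t_0(d)).$$
Thus the dimension, which sets the growth rate over $\mathbb R$, does not affect the order of growth over $\mathbb Q$ in this range.

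### 3.3 Absorption and Local Solutions

Rounding a real design does not prove Proposition 2. For points with denominator $M$, the imbalance in degree $k$ lies in a lattice of spacing $M^{-k}$, which is much finer than the rounding error. We therefore reserve a small set of points whose members can be exchanged to cancel the error exactly.

**Proposition 3** (Absorption). *Let $d\ge5$ and let $t$ be large. There are moderate integers $q$ and $J$ with $q\mid J$, and a number $0<\rho<1$ with $1/\rho$ moderate, such that the following holds. For every integer $M\ge e^t$ coprime to $J$, there are sets*
$$\mathcal A_0\subset\mathcal A\subset S^d\cap(qM)^{-1}\mathbb Z^n,\qquad|\mathcal A|\le\exp(C\sqrt t\log t)\log M,$$
*with this property. Whenever $z=(z_1,\dots,z_t)$ satisfies $z_k\in JM^{-k}\mathbb Z^{D_k}$ for all $k$ and $\|z\|\le\rho$, some $\mathcal A_1\subset\mathcal A$ satisfies*
$$|\mathcal A_1|=|\mathcal A_0|,\qquad\Phi(\mathcal A_1)=\Phi(\mathcal A_0)+z.$$

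It matters that the same $M$ appears in the denominators of $\mathcal A$ and in the errors that can be corrected. As a result, the denominators introduced by $\mathcal A_0$ need separate attention only at the primes dividing $J$. Reserving an absorbing set is an idea from extremal combinatorics [11], and exchanges of points with equal moments are studied in [12]. The construction is in Appendix B.

Divisibility by $J$ is arranged one prime at a time. The next result is proved in Appendix C, and it is the only step that needs exponentially many points.

**Proposition 4** (Local solubility). *Let $d\ge4$, let $t$ be large, and let $h\ge0$ be an integer. There is a positive integer $\nu\le t^C(h+1)$ with the following property. For every prime $p$, every integer $N'\ge(3-2^{-d})2^t$, and every finite set $Y$ of rational points of $S^d$ lying in $p^{-h}\mathbb Z_p^n$, there are $x_1,\dots,x_{N'}\in p^{-\nu}\mathbb Z_p^n$ with*
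$$\langle x_i,x_i\rangle=1,\qquad\sum_i\Phi(x_i)=-\Phi(Y).$$

## 4 Application to Hilbert's Identities

Hilbert's solution of Waring's problem writes $(w_1^2+\dots+w_n^2)^k$ as a positive combination of $2k$-th powers of rational linear forms. Consider the version with equal coefficients and rational unit vectors $x_i$:
$$\sum_{i=1}^N\langle w,x_i\rangle^{2k}=c\,(w_1^2+\dots+w_n^2)^k,\qquad c>0.\tag{2}$$
For $n\ge6$ and large $k$, the least possible $N$ lies between $\frac32\cdot4^k$ and $3\cdot4^k$.

The upper bound is Proposition 2 with $t=2k$. For the lower bound, apply the Laplacian repeatedly to (2). This gives an identity of the same form in each lower even degree, and averaging over $w\in S^d$ identifies the constants with those in (1). The $2N$ points $\pm x_i$ therefore form a $(2k+1)$-design with repetitions allowed, and Proposition 1 applies.

## 5 Discussion

For $d\ge5$, the size of rational designs is governed by the prime 2. In our construction, the odd primes require at most $t^C3^{t/2}$ points, and the exact correction requires at most $\exp(C\sqrt t\log t)$.

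Several questions remain. First, for $d\le4$ we prove only lower bounds. Our absorbing set uses three coordinates to carry a signed configuration and three more to return to the sphere, so it needs $n\ge6$. Second, we do not know whether $N_{\mathbb Q}(d,t)/2^t$ converges. One may take $r\ge(n-4)/2$ at $p=2$, so the lower constant tends to 2 as $d$ grows, while the upper constant stays at 3. Lastly, we have not made $t_0(d)$ explicit, and the proof is not intended as a practical algorithm.

## Appendix

We write $v$ for the $p$-adic valuation. In Appendices B–D, $t$ is sufficiently large in terms of $d$. We use four published results.

- **Real designs** [3]. There is $C_d$ such that real $t$-designs on $S^d$ exist of every size at least $C_dt^d$.
- **Strong approximation** (Sardari [13, Theorem 1.2], with a weaker exponent). For $n\ge5$ there is $c_n\ge1$ with the following property. Let $0<r<1$ and $\lambda\in\mathbb Z^n$, and let $m,H$ be positive integers with $H\ge c_n(m/r)^5$. Suppose that $\langle y,y\rangle=H$ has a solution in $\lambda+m\mathbb Z_p^n$ for every prime $p$. Then it has a solution $y\in\lambda+m\mathbb Z^n$ with $y/\sqrt H$ in any prescribed ball of radius $r$ centered on the sphere.
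- **Three squares** (Gauss and Siegel [14]). For each $\epsilon>0$, every sufficiently large $m\equiv1\pmod8$ has at least $m^{1/2-\epsilon}$ representations as a sum of three squares.
- **Weil's bound** [15]. If $f\in\mathbb F_p[u]$ has degree $k$ with $1\le k<p$, then $|\sum_ue^{2\pi\mathrm if(u)/p}|\le(k-1)\sqrt p$.

### A. Proof of Proposition 1

Let $\chi$ be the indicator of $\mathbb Z_p^\times$, and let $\Delta$ be the forward difference. On functions of period $p$ we have $(1+\Delta)^p=1$, so $\Delta^p\in p\Delta\mathbb Z[\Delta]$. By induction, $\Delta^k\chi$ is divisible by $p^{\lfloor(k-1)/(p-1)\rfloor}$ for $k\ge1$. This is Fleck's congruence.

Let $W$ be the given subspace. By (1) with $k=2$, the set $X$ spans $\mathbb Q^n$. Hence
$$\Lambda=\{w\in W:\langle w,x\rangle\in\mathbb Z_p\text{ for all }x\in X\}$$
is a lattice of rank $r$. For $w\in\Lambda$, the numbers $\langle w,x\rangle$ have vanishing power sums in degrees $1,\dots,t$, by (1). Sum the Mahler expansion
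$$\chi(y)=\sum_{k\ge1}\Delta^k\chi(0)\binom yk$$
over these numbers. The terms with $k\le t$ vanish, so $\sum_x\chi(\langle w,x\rangle)$ is divisible by $p^{\lfloor t/(p-1)\rfloor}$. It is positive when $w\notin p\Lambda$.

Now add over the $p^r-1$ nonzero classes of $\Lambda/p\Lambda$, as in Plotkin's bound for codes. Each $x$ contributes at most $p^r-p^{r-1}$, which proves (a).

For (b), use the following vectors, padded with zeros: $(1,\sqrt{-1})$ at $p=5$; $(1,1,\sqrt{-2})$ at $p=3$; and $(\sqrt{-7},2,1,1,1)$ at $p=2$. For $n\ge6$, use the 2-adic plane spanned by $(\sqrt{-7},0,2,1,1,1)$ and $(0,\sqrt{-7},-1,2,-1,1)$. ∎

### B. Proof of Proposition 3

The letters $A,A_1,A_2$ denote moderate numbers, at least 1, that do not depend on $M$.

The pigeonhole principle gives signed sets with many vanishing moments, but it does not prescribe the first moment that survives. The next lemma prescribes it by wrapping a circle around $S^2$.

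**Lemma B1.** *For $1\le k\le t$, there are a set $U\subset S^2\cap\mathbb Q^3$ of at most $6t^5$ points of moderate height, and signs $\varepsilon(u)=\pm1$, such that*
$$\sum_{u\in U}\varepsilon(u)f(u)=0\quad(\deg f<k),\qquad\sum_{u\in U}\varepsilon(u)(u_1+\mathrm iu_2)^k\ne0.$$

*Proof.* Let $r$ be least with $3^r\ge t^5$, and let $Q$ be the product of the first $r$ primes congruent to 1 modulo 4. Then $\log Q=O(\log^2t)$. There are $4\cdot3^r$ Gaussian integers of modulus $Q$. Divide those with positive real part by $Q$, obtaining a set $Z$ on the unit circle with $t^5\le|Z|\le6t^5$.

For $S\subset Z$, the vector $(\sum_{z\in S}z^j)_{0\le j\le k^2}$ takes at most
$$(3|Z|Q^{k^2})^{2(k^2+1)}=\exp\big(O(t^4\log^2t)\big)<2^{|Z|}$$
values. Two subsets therefore give the same vector. Their difference is a nonzero function $\varepsilon:Z\to\{0,\pm1\}$. Its moments $\mu_j=\sum_z\varepsilon(z)z^j$ vanish for $|j|\le k^2$, since $\mu_{-j}=\overline{\mu_j}$.

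Let $j_0>0$ be least with $\mu_{j_0}\ne0$. The Vandermonde determinant shows that $j_0$ exists and that $k^2<j_0<|Z|$. Write $j_0=ak+b$ with $0\le b<k$, so that $a\ge k$. For rational $c,s$ with $c^2+s^2=1$, define
$$\psi(z)=\big(z^a(c+\mathrm is\operatorname{Re}z),\ s\operatorname{Im}z\big)\in S^2\subset\mathbb C\times\mathbb R.$$
If $\deg f<k$, then $f\circ\psi$ is a Laurent polynomial whose exponents have absolute value at most $(k-1)(a+1)<ak\le j_0$. Its signed sum is therefore zero. The signed sum in degree $k$ is
$$\sum_{h=0}^k\binom khc^{k-h}\Big(\frac{\mathrm is}2\Big)^h\sum_z\varepsilon(z)z^{ak}(z+z^{-1})^h.$$
For $h=b$, the inner sum equals $\mu_{j_0}$. So this is a nonzero binary form of degree $k$ in $(c,s)$. It cannot vanish at all the projectively distinct points
$$(c,s)=\frac{(m^2-1,\,2m)}{m^2+1},\qquad m=1,\dots,k+1.$$
Choose one where it does not vanish. The last coordinate of $\psi$ is injective on $Z$, so we may take $U=\psi(\operatorname{supp}\varepsilon)$. Its denominators divide $Q^{a+1}(m^2+1)$. ∎

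The next lemma uses a product familiar from Atkinson's work on the Erdős–Szekeres problem [16].

**Lemma B2.** *For $1\le k\le t$, there is a moderate positive integer $c_k$ such that, for every integer $e\ge0$, the number $c_k2^e$ is a sum of at most $L=\exp(C\sqrt t\log t)$ terms $\pm\lambda^k$, with integers $1\le\lambda\le A2^{e/k}$.*

*Proof.* Let $m$ be largest with $\binom m2\le k-1$, and put
$$E(T)=\sum_hE_hT^h=(1-T)^{k-1-\binom m2}\prod_{0\le i<j<m}(T^j-T^i).$$
The product is the Vandermonde determinant $\det(T^{ij})_{0\le i,j<m}$. Hence $\sum_h|E_h|\le2^mm!$, where $m\le\sqrt{2k}+1$.

The zero of $E$ at 1 has order exactly $k-1$. Thus $\sum_hE_h(u+h)^k$ is linear in $u$, with a nonzero integer slope $c_k$ of moderate size. Change the sign of $E$ if necessary to make $c_k$ positive. For $e=ka+b$ with $0\le b<k$,
$$c_k2^e=\sum_hE_h\Big\{\big(2^a(2^b+1+h)\big)^k-\big(2^a(1+h)\big)^k\Big\}.\qquad∎$$

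**Directions.** Let $U_k$ be the set from Lemma B1. For $g\in SO(n)$, put
$$V_k(g)=\sum_{u\in U_k}\varepsilon(u)\Phi_k(g(u,0)).$$
No nonzero linear functional vanishes on all these vectors. Otherwise the signed sum would annihilate every rotate of some nonzero element of $H_k$. By irreducibility it would annihilate $H_k$, which contains the real and imaginary parts of $(x_1+\mathrm ix_2)^k$.

The Cayley transforms $g(S)=(I-S)(I+S)^{-1}$ of skew matrices are dense in $SO(n)$. Also, $\det(I+S)^kV_k(g(S))$ is a polynomial of degree at most $nk$ in $S$. Hence the vectors $V_k(g(S))$ already span $\mathbb R^{D_k}$ when the entries of $S$ above the diagonal range over $\{0,\dots,nk\}$. Choose a set $G_k$ of $D_k$ such rotations that gives a basis. Let $q$ be a moderate even common denominator of all the chosen rotations.

Choose a moderate multiple $R$ of 4 with $RU_k\subset q^t\mathbb Z^3$ for all $k$, and replace each $U_k$ by $RU_k$. The vectors $V_k(g)$, $g\in G_k$, are now integral and of moderate height. Let $\Gamma$ be the product of the absolute determinants of these $t$ bases. For each $k$, the integer span of the $k$-th basis contains $\Gamma\mathbb Z^{D_k}$.

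**Blocks.** Let $M$ be odd, let $g\in G_k$, and let $1\le\lambda\le M/(2R)$ be an integer. Choose $y\in\mathbb Z^{n-3}$ with
$$\langle y,y\rangle=M^2-\lambda^2R^2.$$
The right side is congruent to 1 modulo 8 and is at least $3M^2/4$. Since $n\ge6$, there are at least $M^{1/2}$ choices of $y$ when $M\ge e^t$. A *block* is the set of points $g(\lambda u,y)/M\in S^d$, for $u\in U_k$, with signs $\varepsilon(u)$. It has equally many points of each sign.

Let $\beta=(\beta_1,\dots,\beta_t)$ be the signed sum of $\Phi$ over a block. Expand $\Phi_j(g(\lambda u,y))$ by degree in $u$. The terms of degree below $k$ cancel in the signed sum. Each remaining term is an integer vector divisible by $\lambda^k$, because $u\in q^t\mathbb Z^3$. Therefore
$$\beta_j=0\ \ (j<k),\qquad\beta_k=(\lambda/M)^kV_k(g),\qquad\beta_j\in\lambda^kM^{-j}\mathbb Z^{D_j}\ \ (j>k).\tag{3}$$
Since $\lambda$ and $|y|$ are at most $M$, the same expansion gives $\|\beta\|\le A(\lambda/M)^k$. These conclusions hold for every choice of $y$.

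**Switches.** Put $P=q\Gamma\prod_kc_k$ and $b_t=0$. For $k<t$, let $b_k$ be the least multiple of $k$ exceeding $b_{k+1}$. Then $b_1\le t^2$, so $J=P^{b_1+1}$ is moderate. It is even, so every $M$ coprime to $J$ is odd. Put $\eta=(2AR)^{-t}$.

For each $k$, each $g\in G_k$, each sign, and each $e\ge0$ with $2^eP^{b_k}M^{-k}\le\eta$, we form a *switch*. For every term $\pm\lambda^k$ in the representation of $c_k2^e$ from Lemma B2, take a block with parameter $P^{b_k/k}\lambda$. Multiply its signs by the sign of the term and by the sign of the switch. These blocks are allowed, because
$$P^{b_k/k}\lambda\le A\eta^{1/k}M\le M/(2R).$$
By (3), the signed sum of $\Phi$ over the switch:

- vanishes in degrees below $k$;
- equals $\pm c_k2^eP^{b_k}M^{-k}V_k(g)$ in degree $k$;
- lies in $P^{b_k}M^{-j}\mathbb Z^{D_j}$ in each degree $j>k$;
- has norm at most $A_12^eP^{b_k}M^{-k}$.

There are at most $2D(t\log_2M+1)$ switches. Together they contain at most $\exp(C\sqrt t\log t)\log M<M^{1/2}$ points. Choose the vectors $y$ one block at a time. Each earlier point excludes at most one $y$ for the current block, so all points can be made distinct.

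Let $\mathcal A$ be the set of all these points, and let $\mathcal A_0$ be the set of negative ones. To *activate* a switch is to replace its negative points by its positive points. This preserves cardinality and adds the signed sum of the switch to the imbalance.

**Correction.** We remove the components of $z$ in increasing degree. Before stage $k$, suppose that the residual satisfies
$$z_j=0\ \ (j<k),\qquad z_j\in P^{b_k+1}M^{-j}\mathbb Z^{D_j}\ \ (j\ge k).$$
This holds for $k=1$. Since $c_k\Gamma$ divides $P$, there are integers $m_g$ with
$$z_k=\sum_{g\in G_k}m_gc_kP^{b_k}M^{-k}V_k(g).$$
The inverse of the basis matrix has moderate height. After enlarging $A_1$, we therefore have $|m_g|P^{b_k}M^{-k}\le A_1\|z\|$.

If $A_1\|z\|\le\eta$, the switches indicated by the sign and binary digits of each $m_g$ are all available. Activate them and subtract their signed sums from $z$. This removes $z_k$. It preserves the divisibility needed at the next stage, since $b_k\ge b_{k+1}+1$. It multiplies $\|z\|$ by at most $A_2=1+DA_1^2$. All $t$ stages therefore succeed with $\rho=\eta/(A_1A_2^t)$. ∎

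### C. Proof of Proposition 4

We first solve a moment problem on a line, then in affine space, and finally on the sphere.

**Lemma C1.** *Let $p<t^4$. Put $b=2$ if $p=2$, and $b=1$ otherwise. There is a power $K\le t^73^{t/2}$ of $p$ with the following property. For any finitely supported family of integers $(\kappa_u)_{u\in\mathbb Z}$ divisible by $K$, there are $h_0,\dots,h_{t-1}\in\mathbb Z_p$ such that*
$$\sum_{j=0}^{t-1}\{f(j+h_j)-f(j)\}=\sum_u\kappa_u\{f(u+b)-f(u)\}\qquad(\deg f\le t).$$

*Proof.* Let $L_0,\dots,L_{t-1}$ be the Lagrange polynomials for the nodes $0,\dots,t-1$. They are integer-valued. Expanding $f'$ in this basis reduces the problem to
$$\sum_j\int_j^{j+h_j}L_i=\sum_u\kappa_u\int_u^{u+b}L_i\qquad(0\le i<t),\tag{4}$$
where integrals are differences of polynomial antiderivatives.

Put $\ell=\lfloor\log_pt\rfloor$. For integer $u$, the polynomial $L_i(u+x)$ is an integer combination of the $\binom xk$ with $k<t$. The coefficients of $\binom xk$ have valuation at least $-t/(p-1)$. For $p=2$, those of $\binom{2x}k$ have valuation at least $-t/2$, because at least half of the factors $2x-j$ are divisible by 2. Integration loses at most $\ell$. Thus, with
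$$K=p^{\lfloor t/(b(p-1))\rfloor+3\ell+1}\le t^73^{t/2},$$
the right side of (4) lies in $p^{2\ell+1}\mathbb Z_p$.

From $\binom xk=\frac xk\prod_{0<a<k}(\frac xa-1)$, the coefficient of $x^r$ in $L_i(j+x)$ has valuation at least $-r\ell$. Its constant term is $\delta_{ij}$. Substitute $h_j=p^{2\ell+1}y_j$ and divide (4) by $p^{2\ell+1}$. The linear part of the left side is $y_i$. For $r\ge1$, the coefficient of $y_j^{r+1}$ has valuation at least $(2\ell+1)r-r\ell-\ell\ge1$. The system therefore has the form $y+pF(y)=y^*$, with $F$ and $y^*$ integral. The contraction principle solves it. ∎

Let $\mathcal M_1$ be the set of nonconstant monomials of degree at most $t$ in $d$ variables $z=(z_1,z')$. Let $\mathcal M_2$ be the subset divisible by $z_1$. Put $\mathcal B=\{1,\dots,t\}^d$.

**Lemma C2.** *For every prime $p$, there are multisets $Z_1,Z_2\subset\mathbb Z_p^d$, each containing $\mathcal B$, such that*
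$$\sum_{z\in Z_i}f(z)=0\quad(f\in\mathcal M_i,\ i=1,2),\qquad|Z_1|+|Z_2|\le(3-2^{-d})2^t.$$

*Proof.* We construct $Z_1$, and obtain $Z_2$ from it by deleting the points with $z_1=0$.

*The case $p\ge t^4$.* Consider the equations $\sum_{i=1}^{5t}u_i^j=-1$ for $1\le j\le t$. By orthogonality and Weil's bound, their number of solutions over $\mathbb F_p$ is at least
$$p^{4t}-(t\sqrt p)^{5t}\ge p^{4t}-p^{15t/4}.$$
At most $p^tt^{5t}\le p^{9t/4}$ tuples have fewer than $t$ distinct entries. Some solution therefore has an invertible Vandermonde minor in its Jacobian, and it lifts to $\mathbb Z_p$. Let $Z_1$ consist of $\mathcal B$ and all points $u_iz$ with $z\in\mathcal B$. It has the required sums and has size $(5t+1)t^d$.

*The case $p<t^4$.* Take $b$ and $K$ from Lemma C1. We work with integer-valued signed measures on $G=\{0,\dots,t+1\}^d$, identifying the unit mass at $y$ with the monomial $T^y$.

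For odd $p$, put $\Omega=0$. For $p=2$, put
$$\Omega=\sum_{\emptyset\ne S\subset\{1,\dots,d\}}(-1)^{|S|}(1-T_{\min S})^{t+1-|S|}\prod_{i\in S}(1-T_i).$$
Each summand is a product of $t+1$ differences, so $\Omega$ annihilates all polynomials of degree at most $t$. Modulo the relations $T_i^2=1$, we have $(1-T_i)^2=2(1-T_i)$, and hence
$$\Omega\equiv2^{t+1-d}\prod_i(1+T_i)-2^{t+1}.$$
So, for $p=2$, the measure $\Omega$ has mass $2^{t+1-d}$ on each nonzero class modulo 2.

On each axis-parallel line meeting $G$, take the $t$ points whose free coordinate is $0,\dots,t-1$. Call the resulting multiset $\mathcal C$, and put $\mu=\Omega-\mathcal B-\mathcal C$. Define a measure $\mu'$ on $G$ in two steps:

- Outside $\{0,\dots,b-1\}^d$, let $\mu'$ be the residue of $\mu$ modulo $K$ in $[0,K)$.
- On $\{0,\dots,b-1\}^d$, choose its values so that $\mu'$ and $\mu$ have the same mass on each class modulo $b$.

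Then $\mu-\mu'$ is divisible by $K$ and has mass zero on every class. It is therefore a combination, with coefficients divisible by $K$, of differences between points of $G$ that are $b$ apart along an axis.

Apply Lemma C1 on each line. This replaces $\mathcal C$ by a multiset $\mathcal C'\subset\mathbb Z_p^d$ of the same size, such that $\mathcal C'-\mathcal C$ agrees with $\mu-\mu'$ on polynomials of degree at most $t$. On these polynomials, $\mathcal B+\mathcal C'+\mu'$ agrees with $\Omega$ and so vanishes.

Discard the mass $\mu'(0)$, which does not affect $\mathcal M_1$, and call the result $Z_1$. For $p=2$, the mass of $\mu'$ at each nonzero point of $\{0,1\}^d$ is $2^{t+1-d}-O(Kt^C)>0$. All other remaining masses are nonnegative and total $O(Kt^C)=o(2^t)$. Thus $Z_1$ is a multiset. For odd $p$ its size is $o(2^t)$, uniformly in $p$. For $p=2$,
$$|Z_1|=(2-2^{1-d}+o(1))2^t,\qquad|Z_2|=(1+o(1))2^t.\qquad∎$$

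**Coordinates on the sphere.** Since $n\ge5$, there are linear coordinates $(X_1,X_2,X')$ over $\mathbb Q_p$ in which
$$\langle x,x\rangle=X_1X_2+Q(X'),$$
where $Q$ is a quadratic form over $\mathbb Z_p$. The change of coordinates and its inverse have entries in $p^{-C}\mathbb Z_p$. Indeed, for odd $p$ a hyperbolic plane splits off over $\mathbb Z_p$, and for $p=2$ we fix one change of coordinates for each $n$.

On the sphere, $X_1X_2=1-Q(X')$. The polynomial functions of degree at most $t$ are therefore spanned by 1, by the $f(X_1,X')$ with $f\in\mathcal M_1$, and by the $f(X_2,X')$ with $f\in\mathcal M_2$. It suffices to make the sum of each such monomial $F$ over the new points equal to
$$\tau_F=(N'+|Y|)\int F\,d\sigma-\sum_{x\in Y}F(x).$$
Here the integral is extended $\mathbb Q_p$-linearly from rational polynomials. The denominators of the spherical moments of degree $2k$ divide $n(n+2)\cdots(n+2k-2)$. Hence $v(\tau_F)\ge-h'$ for some integer $0\le h'\le t^C(h+1)$ that does not depend on $p$, $N'$ or $Y$.

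**Nonsingularity.** A nonzero combination of monomials in $\mathcal M_i$ has a nonzero partial derivative of degree below $t$, which cannot vanish on all of $\mathcal B$. So the system of Lemma C2 has full Jacobian rank with respect to the coordinates of the two copies of $\mathcal B$.

Select coordinates $\xi$, with initial value $\xi_0$, that give an invertible square Jacobian $H$. Its determinant is a nonzero integer of moderate size. There is therefore an integer $\delta$, with $t\le\delta\le t^C$, such that $v(\det H)\le\delta$ for every $p$. Write $\Psi_0(\xi)$ for the vector of sums in Lemma C2, with all other coordinates fixed. It is a polynomial map over $\mathbb Z_p$, and $\Psi_0(\xi_0)=0$.

**Deformation.** Put $a=2\delta+1$ and $s=a(t+1)+h'$. Rescale by
$$(X_1,X_2,X')=(p^{-2s}w_1,\ p^{-2s}w_2,\ p^{-s}w').$$
The sphere becomes $w_1w_2=p^{2s}\theta(w')$, where $\theta=p^{2s}-Q$.

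Add copies of the origin to $Z_1$ until $|Z_1|+|Z_2|=N'$. Whenever $v(z_1)>s$, replace $z_1$ by $p^s$. This changes the sums only by multiples of $p^s$. Now map the two multisets to the sphere by
$$z\in Z_1\mapsto\Big(z_1,\ \frac{p^{2s}\theta(z')}{z_1},\ z'\Big),\qquad z\in Z_2\mapsto\Big(\frac{p^{2s}\theta(p^az')}{z_1},\ z_1,\ p^az'\Big).$$

Let $\xi$ vary in the ball $\xi\equiv\xi_0\pmod{p^{\delta+1}}$. Each fraction above has valuation at least $s$. At the moving points $v(z_1)\le\delta$, so each fraction is Lipschitz in $\xi$ with constant at most $p^{2\delta-2s}\le p^{-s}$.

Write the required equations in the coordinates $w$, and divide the equation for $w_2^jw'^\alpha$ with $j\ge1$ by $p^{a|\alpha|}$. The terms then have the following sizes.

- For $f\in\mathcal M_1$, the points from $Z_1$ contribute $\sum f(z)$, and those from $Z_2$ contribute multiples of $p^a$.
- For $f\in\mathcal M_2$, the points from $Z_2$ contribute $\sum f(z)$, and those from $Z_1$ contribute multiples of $p^{s-at}$.
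- Every right side has valuation at least $s-h'$.

The system is thus $\Psi_0(\xi)+E(\xi)=0$, where both the norm and the Lipschitz constant of $E$ on the ball are at most $p^{-a}$. Consider the map
$$\xi\mapsto\xi-H^{-1}\{\Psi_0(\xi)+E(\xi)\}.$$
Since $\|H^{-1}\|_p\le p^\delta$, it moves $\xi_0$ by at most $p^{-\delta-1}$. Its Lipschitz constant is at most $p^\delta\max(p^{-\delta-1},p^{-a})=p^{-1}$. It therefore has a fixed point in the ball, and this point solves the system. All coordinates $w$ are integral, so we may take $\nu=2s+C$. ∎

### D. Proof of Proposition 2

First suppose that $3\cdot2^t\le N<6\cdot2^t$.

**Parameters.** Take $q,J,\rho$ from Proposition 3. Take $\nu$ from Proposition 4 with $h=\lfloor\log_2q\rfloor$. Let $A\ge1$ be a moderate Lipschitz constant for $\Phi$ on the sphere. Put
$$B=J^\nu,\qquad m=JB^t,\qquad r=\frac\rho{AN},\qquad r'=\frac r{20N}.$$
Let $M$ be the least integer with
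$$M\equiv1\pmod J,\qquad M\ge\max\{e^t,\ c_n(m/r')^3\}.$$
Then $M$ is moderate. Proposition 3 supplies sets $\mathcal A_0\subset\mathcal A$ with $|\mathcal A|\le\exp(C\sqrt t\log t)$. In particular,
$$N'=N-|\mathcal A_0|\ge(3-2^{-d})2^t.$$

**Local solutions.** For each $p\mid J$, the set $\mathcal A_0$ lies in $p^{-h}\mathbb Z_p^n$. Proposition 4 gives $p$-adic points $x_1^{(p)},\dots,x_{N'}^{(p)}$ on the sphere with
$$Bx_i^{(p)}\in\mathbb Z_p^n,\qquad\sum_i\Phi(x_i^{(p)})=-\Phi(\mathcal A_0).$$

For the real place, put $n_1=\lceil C_dt^d\rceil$. For each $x\in\mathcal A_0$, rotate a real design of size $n_1$ so that it contains $x$, and keep its other points. Add a real design of size $N-n_1|\mathcal A_0|$, which is at least $n_1$. This gives real points $x_1^{(\infty)},\dots,x_{N'}^{(\infty)}$, not necessarily distinct, whose imbalance is also $-\Phi(\mathcal A_0)$.

**Approximation.** We choose rational points $x_1,\dots,x_{N'}$ in turn. The ball of radius $r$ about $x_i^{(\infty)}$ contains $2N$ disjoint balls of radius $r'$ centered along a great circle. One of them avoids both $\mathcal A$ and the points already chosen.

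Apply strong approximation in this ball with $H=(BM)^2$ and modulus $m$. The local solution is $BMx_i^{(p)}$ at $p\mid J$, and $(BM,0,\dots,0)$ at every other prime. The Chinese remainder theorem supplies the residue $\lambda$. We obtain $y_i\in\mathbb Z^n$ such that $x_i=y_i/(BM)$ lies on $S^d$ and
$$|x_i-x_i^{(\infty)}|\le r,\qquad y_i-BMx_i^{(p)}\in m\mathbb Z_p^n\quad(p\mid J).$$
The points $x_i$ are distinct and lie outside $\mathcal A$.

**Exact correction.** Put $z=-\Phi(\mathcal A_0)-\sum_i\Phi(x_i)$. We check the hypotheses of Proposition 3 at each place.

- Comparison with the real solution gives $\|z\|\le NAr=\rho$.
- For $p\mid J$, comparison with the $p$-adic solution gives $z_k\in m(BM)^{-k}\mathbb Z_p^{D_k}\subset J\mathbb Z_p^{D_k}$.
- For $p\nmid J$, both $q$ and $B$ are units, so $M^kz_k$ is $p$-integral.

Hence $z_k\in JM^{-k}\mathbb Z^{D_k}$ for every $k$, and Proposition 3 gives a set $\mathcal A_1$. The set
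$$X=\mathcal A_1\cup\{x_1,\dots,x_{N'}\}$$
has $N$ distinct rational points and satisfies $\Phi(X)=0$. Its coordinates have the moderate common denominator $qBM$. This proves (b), and it proves (a) in this range.

Every larger $N$ is a sum of integers in $[3\cdot2^t,6\cdot2^t)$. Take a design of each of these sizes. The rotations that make two given finite subsets of the sphere meet form a closed set with empty interior, and rational rotations are dense in $SO(n)$. We can therefore rotate the designs rationally so that they are disjoint. Their union is a rational $t$-design of size $N$. ∎
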